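# Naked singularities from smooth data in Einstein-dilaton-Gauss-Bonnet gravity: a regular evolution scheme and a stable violation of weak cosmic censorship

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of black holes near the minimum mass in Einstein-dilaton-Gauss-Bonnet gravity suggest that weak cosmic censorship may fail, but they lose hyperbolicity before reaching a singularity. We prove that it does fail in spherical symmetry, for all nonzero couplings and without phantom matter. We reduce the field equations to a Monge-Ampère equation, and then to a semilinear hyperbolic system that stays regular at null infinity and at the curvature singularities constructed here. On any static solution with positive mass and nonzero dilaton charge, a smooth wave packet of arbitrarily small energy can make the Gauss-Bonnet invariant diverge near any prescribed large radius. The equations remain strictly hyperbolic, the singularity is visible from infinity, and future null infinity is incomplete. This happens for an open set of spherical initial data. It also happens for data whose curvature is initially arbitrarily close to that of a static black hole.

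## I. Introduction & Motivations

The weak cosmic censorship conjecture [1,2] asserts that generic regular initial data do not produce singularities visible from afar. Its precise form is that future null infinity is complete [3]. For a massless scalar field in spherically symmetric General Relativity, Christodoulou showed that naked singularities exist but are unstable in his class of data [4]. A counterexample must therefore survive perturbations.

Corelli, De Amicis, Ikeda and Pani [5] tested the conjecture in Einstein-dilaton-Gauss-Bonnet (EdGB) gravity [6], treated as an exact classical theory. They used a phantom wave packet to push a black hole (BH) below its minimum mass. The curvature grew, but an elliptic region crossed the apparent horizon and ended the simulation. They left two questions open: whether a naked singularity can form dynamically in this theory, and whether some evolution scheme remains hyperbolic at the singularity.

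The elliptic regions, first seen in Ref. [7], have since been shown to be gauge independent [8,9]. They have also been related to the singularity inside static BHs [10] and to the minimum mass [11]. Numerical evidence for naked singularities in this class of theories is reviewed in Ref. [12].

The closest analytical work is by Reall, Tanahashi and Way [13] for Lovelock gravity, and by Tanahashi and Ohashi [14] for shift-symmetric Horndeski gravity. They showed that transport equations for discontinuities in second derivatives can blow up, and Ref. [13] discussed the consequences for cosmic censorship. Our mechanism is of the same type. To our knowledge, however, there has been no proof that smooth EdGB data form a singularity visible from infinity.

Here we answer both questions affirmatively. We obtain:

1. an exact hyperbolicity criterion that involves only first derivatives of the fields;
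2. a semilinear evolution scheme in which a curvature singularity is a zero of a smooth Jacobian;
3. open sets of smooth data that form naked singularities, with the solution controlled up to null infinity.

The third result applies to hairy BHs of any mass, including the minimum one, and to horizonless data on $\mathbb R^3$. It does not determine the end state of the particular simulation in Ref. [5].

Several tools are classical. Characteristic coordinates for Monge-Ampère equations go back to Lewy [15,16], and the resulting singularities resemble the edges of pseudospherical surfaces [17]. Detecting blow-up through a Jacobian is standard in shock formation [18]. We treat infinity by Penrose's conformal method with hyperboloidal data [19].

Section II reduces the field equations, and Sec. III describes the static backgrounds. Section IV presents the evolution scheme. The main theorem is stated and proved in Sec. V and discussed in Sec. VI. Three appendices contain the supporting computations.

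## II. Framework

We use the action of Ref. [5] with no phantom field,

$$
\frac1{16\pi}\int d^4x\sqrt{-g}\,\big[\mathcal R-(\partial\phi)^2+2F(\phi)\,\mathcal G\big]. \tag{1}
$$

We assume only that $F$ is smooth and that $F'\neq0$ at the asymptotic value of $\phi$. This covers $F=\lambda e^{-\gamma\phi}$ for all $\lambda\gamma\neq0$, and also the shift-symmetric theory. We take $\psi=8F(\phi)$ as the scalar variable and set $k(\psi)=1/(64F'^2)$, $k'=dk/d\psi$.

### A. Spherical reduction and hyperbolicity

Write $ds^2=h_{ab}dx^adx^b+r^2d\Omega^2$. From now on $\nabla$, $\Box$ and the Gaussian curvature $K$ refer to the two-dimensional metric $h$. Define

$$
\begin{gathered}
\sigma=1-(\nabla r)^2=\frac{2m}{r},\qquad \mu=r-\nabla r\cdot\nabla\psi,\qquad Y=(\nabla\psi)^2,\\
H=\nabla\nabla r,\qquad S=h-\nabla\nabla\psi,\qquad T=\nabla\psi\,\nabla\psi-\tfrac12Yh .
\end{gathered}\tag{2}
$$

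Here $m$ is the Misner-Sharp mass. Traces and determinants are taken with one index raised, and $\langle S,H\rangle=\operatorname{tr}S\operatorname{tr}H-\operatorname{tr}(SH)$.

The independent Riemann components are $K$, $-H/r$ and $\sigma/r^2$, so that $\mathcal G=8(\sigma K+2\det H)/r^2$. The field equations are (see also Ref. [8])

$$
2\mu H=\sigma S-kr^2T, \tag{3}
$$

$$
\mu K=\langle S,H\rangle+\tfrac12krY, \tag{4}
$$

$$
k\Big(\Box\psi+\frac2r\nabla r\cdot\nabla\psi\Big)+\frac12k'Y+\frac{\mathcal G}{8}=0 . \tag{5}
$$

Introduce the first-order quantities

$$
a=\frac{3\sigma^2}{2kr^2\mu^2},\qquad \beta=\frac{\sigma}{\mu^2},\qquad
n=\frac{2(r-\mu)}r+\Big(\frac{k'}{2k}+\frac{\sigma}{2r\mu}\Big)Y+\frac{kr^2Y^2}{24\mu^2}. \tag{6}
$$

Eliminating $H$ and $K$ with Eqs. (3) and (4), and using $\det T=-Y^2/4$, we find

$$
\frac{\mathcal G}{8k}=a\det S-\beta\langle S,T\rangle+\frac{\sigma Y}{2r\mu}-\frac{kr^2Y^2}{8\mu^2}.
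$$

Since $\Box\psi=2-\operatorname{tr}S$, Eq. (5) becomes

$$
a\det S-\langle S,h+\beta T\rangle+2+n-\frac{kr^2Y^2}{6\mu^2}=0 . \tag{7}
$$

For $\sigma\ne0$, multiplying by $a$ and completing the determinant gives the equivalent Monge-Ampère form

$$
\det P=\Delta,\qquad P:=h+\beta T-aS,\qquad \Delta:=1-a(2+n). \tag{8}
$$

The principal symbol of Eq. (7) is the cofactor matrix of $P$. The spherical equations are therefore strictly hyperbolic exactly where $\Delta>0$. Although $P$ contains second derivatives, $\Delta$ does not.

As a check, on a static horizon we have $\sigma=1$, $\mu=r$ and $Y=0$. There $\Delta=1-192F'^2/r^4$, which is the radicand in the known horizon regularity condition [5,6].

### B. Equations in a null frame

Where $N:=\sqrt{1-\sigma}>0$, write $h=-4\theta^+\theta^-$ and fix the boost freedom by $r_\pm=\pm N$. The vector dual to $\theta^+$ is outgoing. With connection form $\omega$,

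$$
dr=N(\theta^+-\theta^-),\qquad d\psi=\psi_+\theta^++\psi_-\theta^-,\qquad d\theta^\pm=\mp\,\omega\wedge\theta^\pm . \tag{9}
$$

We have $Y=-\psi_+\psi_-$, $\nabla\psi_\pm=d\psi_\pm\mp\psi_\pm\omega$ and $\nabla r_\pm=\pm dN-N\omega$. Equation (3) reads

$$
2\mu\nabla r_\pm=\sigma S_\pm-kr^2\psi_\pm^2\theta^\pm,\qquad S_\pm=-2\theta^\mp-\nabla\psi_\pm . \tag{10}
$$

Put $\psi_\pm=\Pi\pm Q$, so that $\mu=r-NQ$, and let $\nu=4\mu N+2\sigma Q$. The sum and difference of Eqs. (10) give

$$
\nu\,\omega=2\sigma(\theta^++\theta^-+d\Pi)+kr^2(\psi_+^2\theta^++\psi_-^2\theta^-), \tag{11}
$$

$$
\frac{4\mu}{N}\,dm=2\sigma(r\,dQ-Q\,dr-r\Pi\,\omega)+kr^3(\psi_+^2\theta^+-\psi_-^2\theta^-). \tag{12}
$$

Finally, $d\omega=-2K\theta^+\wedge\theta^-$, so Eq. (4) is

$$
\mu\,d\omega=\tfrac12(S_+\wedge\nabla r_-+\nabla r_+\wedge S_-)-krY\theta^+\wedge\theta^- . \tag{13}
$$

To include null infinity we use the rescaled variables

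$$
x=\frac1r,\quad \psi_-=xA,\quad\psi_+=x^2B,\quad\eta^+=x^2\theta^+,\quad\eta^-=\theta^- . \tag{14}
$$

We call $z=(x,\psi,m,A,B)$ the *state*. It contains the fields and their first derivatives.

## III. Static dilatonic solutions at large distance

In a static solution $\Pi=0$ and $\omega=\omega_0(\theta^++\theta^-)$, where $\omega_0=(2\sigma+kr^2Q^2)/\nu$. The eigenvalues of $S$ are $S_0=1-\omega_0Q$ and $1-N\,dQ/dr$. Equation (7) becomes

$$
\Big(1-\frac{\beta Q^2}{2}-aS_0\Big)N\frac{dQ}{dr}=-n+\frac{kr^2Q^4}{6\mu^2}-aS_0-\omega_0Q\Big(1+\frac{\beta Q^2}{2}\Big). \tag{15}
$$

We abbreviate this as $dQ/dr=\mathcal F(r,\psi,m,Q)$.

With $Q=x^2B$, the function $\mathcal F$ equals $-2x^3B$ plus $x^4$ times a smooth function of $(x,\psi,m,B)$. Hence Eqs. (9), (12) and (15) are ordinary differential equations for $(\psi,m,B)$ that are regular at $x=0$.

We call a solution *hairy* if $m\to M>0$ and $\phi=\phi_\infty-D/r+\dots$ with $D\neq0$. Then $kB^2\to D^2$. The dilatonic BHs of Refs. [5,6] are examples. We shall use only the region $r\ge r_1$, where $r_1$ is large and depends on the solution.

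Write $\theta^++\theta^-=e^\Phi dt$, where $N\,d\Phi/dr=\omega_0$, and let $U=t-\int e^{-\Phi}dr/N$. Then

$$
\eta^-=\tfrac12e^\Phi dU,\qquad \eta^+=x^2\eta^--dx/N .
$$

In the coordinates $(U,x)$, the state is therefore smooth, and $\eta^\pm$ is a smooth coframe, up to future null infinity $x=0$.

## IV. Initial value problem in characteristic coordinates

### A. System of equations

Assume $0<\sigma<1$ and $\mu,\nu,\Delta>0$. Set $\delta=\sqrt\Delta$ and

$$
c_1=\frac{2(1-a+\delta)}a,\quad c_2=\frac{2(1-a-\delta)}a,\quad b_\pm=\frac{2kr^2\psi_\pm^2}{3\sigma},\quad\Psi_\pm=\nabla\psi_\pm+b_\pm\theta^\pm . \tag{16}
$$

The one-forms $P_\pm=P_{\pm b}\theta^b=a\Psi_\pm-2(1-a)\theta^\mp$ satisfy

$$
(P_++2\delta\theta^-)\wedge(P_--2\delta\theta^+)=4(\Delta-\det P)\,\theta^+\wedge\theta^- ,
$$

and likewise with $\delta\to-\delta$. On a solution, each pair of factors therefore has a common kernel. These two distinct lines are the characteristic directions.

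Choose coordinates $(u,v)$ along them, with $\partial_u$ ingoing and $\partial_v$ outgoing. Then

$$
\begin{aligned}
\text{on }\partial_u:&\qquad \Psi_+=c_2\theta^-,\quad \Psi_-=c_1\theta^+,\\
\text{on }\partial_v:&\qquad \Psi_+=c_1\theta^-,\quad \Psi_-=c_2\theta^+ .
\end{aligned}\tag{17}
$$

Write $\theta^\pm_u=\theta^\pm(\partial_u)$, and similarly for $v$. Conversely, wherever the Jacobian $J$ below is nonzero, Eqs. (17) give

$$
P_{uu}=P_{vv}=0,\qquad P_{uv}=P_{vu}=-2\delta J,\qquad J:=\theta^+_v\theta^-_u-\theta^+_u\theta^-_v . \tag{18}
$$

The coordinate determinant of $h$ is $-4J^2$, so $P$ is symmetric and $\det P=\Delta$.

Now regard $\eta^+,\eta^-,dA,dB$ as four independent one-forms. Equations (9), (11) and (12) express $dz$ linearly in them, through a matrix $Z(z)$, and express $d\eta^\pm$ quadratically. Since $c_1\neq c_2$, Eqs. (17) can be written as

$$
\pi^1(\partial_u)=\pi^2(\partial_u)=0,\qquad \pi^3(\partial_v)=\pi^4(\partial_v)=0,
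$$

where $\pi^1,\dots,\pi^4$ is another basis, with coefficients depending on $z$.

Our unknowns are $z$ and the remaining components,

$$
w=(\pi^3,\pi^4)(\partial_u),\qquad y=(\pi^1,\pi^2)(\partial_v).
$$

We also regard $w$ and $y$ as vectors on which the forms are evaluated, so that $\theta^\pm(w)=\theta^\pm_u$. For $x>0$, Eqs. (17) show that each of these vectors is determined by its components $\theta^\pm$.

The two-forms $d\pi^j$ are quadratic in the $\pi$'s. Evaluating them on $(\partial_u,\partial_v)$ gives the evolution system

$$
\partial_uz=Z(z)\,w,\qquad \partial_uy=\Gamma(z)[w,y],\qquad\partial_vw=\tilde\Gamma(z)[w,y], \tag{19}
$$

with $\Gamma$ and $\tilde\Gamma$ bilinear.

This is a semilinear hyperbolic system whose coefficients depend only on $z$. In particular, **it is regular where $J=0$**. Appendix B shows that, near a hairy solution, the $\pi^j$ can be chosen so that it is also regular at $x=0$.

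### B. Initial data and their development

We give data on the curve $\Sigma=\{(u,v)=(-s,s):0\le s\le1\}$ and solve in the triangle

$$
\mathcal T=\{u\le0,\ v\le1,\ u+v\ge0\}.
$$

Initial data are smooth functions $(z,w,y)(s)$ satisfying the constraints

$$
dz/ds=Z(z)(y-w). \tag{20}
$$

We require $\Sigma$ to be hyperboloidal: $x>0$ for $s<1$, $x(1)=0$, and $\eta^+(y-w)>0>\eta^-(y-w)$. We also require $J>0$. At $x=0$, the sign of $J$ always means that of the smooth function $x^2J$.

By Appendix B, $\partial_ux=O(x^2)$. Hence $v=1$ is future null infinity, and $x>0$ elsewhere.

We use the uniform norm of $(z,w,y)$ as the topology on data. Geometrically this is a $C^2$ topology with weights at infinity. A set that is open in it is also open in the smooth topology.

**Proposition.** *A smooth solution of Eq. (19) with data satisfying Eq. (20) solves the field equations (3)–(5) wherever $x>0$ and $J>0$.*

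*Proof.* Let $\Xi=\partial_vz-Z(z)y$, which vanishes on $\Sigma$. Equation (19) gives

$$
\partial_u\Xi=(\partial_zZ\cdot\Xi)\,w-d^2z(w,y).
$$

Here $d^2z$ is the two-form obtained by differentiating the expression for $dz$ with the rules (9), (11) and (12). Appendix A shows that $d^2z(w,y)=0$ identically. Thus $\Xi=0$.

Equations (9)–(12) and (17) now hold, which gives Eqs. (3) and (7). Appendix A also gives Eq. (4), and Eq. (5) follows. ∎

As usual in higher-curvature theories, causality is defined by the characteristics [13]. The past of $(u,v)$ consists of the points of $\mathcal T$ with $u'\le u$ and $v'\le v$. A Cauchy development is a smooth spherical solution whose characteristic coordinates range over a set containing the past of each of its points.

Solutions of Eq. (19) are unique, and $J$ cannot vanish where the metric is nondegenerate. Therefore, if the solution of Eq. (19) exists on all of $\mathcal T$, the maximal development is

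$$
\mathcal M=\{\text{points with }v<1\text{ whose entire past has }J>0\}.
$$

### C. Curvature

From Eq. (18), $\operatorname{tr}P=2\delta+4\delta\,\theta^+_u\theta^-_v/J$. By definition, we also have $\operatorname{tr}P=2(1-a)+a\Box\psi$. Substituting in Eq. (5) gives

$$
\mathcal G=-\frac{32k\delta}{a}\,\frac{\theta^+_u\theta^-_v}{J}+(\text{a smooth function of }z). \tag{21}
$$

A zero of $J$ at which $\theta^+_u\theta^-_v\neq0$ is thus a true curvature singularity.

## V. Gedanken experiments with thin dilaton wave packets

**Theorem.** *Fix a static hairy solution. There is $r_1$ such that, for every $r_*>2r_1$ and every $\kappa>0$, there are two nonempty open sets of smooth initial data, called outgoing and ingoing. Their states, and hence their masses, differ from the static ones by less than $\kappa$. For all these data:*

1. *The state is bounded on $\mathcal M$, with $\Delta>1/2$ and $2m/r<1/2$. There is no elliptic region and no trapped sphere.*
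2. *The invariant $\mathcal G$ diverges at a boundary sphere $q$ of $\mathcal M$, with $|r(q)-r_*|<\kappa$.*
3. *The singularity is naked. For outgoing data, $q$ is the past endpoint, at finite affine distance, of a null geodesic in $\mathcal M$ that reaches null infinity. For ingoing data, dilaton characteristics in $\mathcal M$ reach null infinity from points where $|\mathcal G|$ is arbitrarily large.*
4. *Future null infinity is incomplete.*

*Each set contains data induced by asymptotically flat Cauchy data on $t=0$ that are unperturbed inside an annulus and static outside it. In the ingoing case, the second derivatives of $\phi$ and the Riemann tensor on $t=0$ can also be taken within $\kappa$ of their static values.*

Bars will denote the static solution. We take $r_1$ large enough that $\bar\Delta>3/4$ and $\bar\sigma<1/4$ for $r\ge r_1$. By Eq. (B1), the outgoing characteristics have slope

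$$
p:=\frac{\theta^-(\bar y)}{\theta^+(\bar y)}=\tfrac12MB^2x^7\,[1+O(x)]>0 . \tag{22}
$$

By time reflection, $\theta^+(\bar w)/\theta^-(\bar w)=p$ as well. Dilaton waves on the background are therefore slightly slower than light.

Choose a hyperboloidal curve $\Sigma$ from $r=r_1$ to null infinity, and label the characteristics by the points where they cross it. By Sec. III, the static solution is then a smooth solution of Eq. (19) on the closed triangle $\mathcal T$, with $\bar J>0$.

### A. Transport along a characteristic

Along an outgoing characteristic of the background, consider the linear equation

$$
\partial_vw=\tilde\Gamma(\bar z)[w,\bar y].
$$

One solution is $\bar w$. Let $w_*$ be the solution with $\theta^\pm(w_*)=\theta^\pm(\bar y)$ at $r=r_*$, and write

$$
\theta^\pm(w_*)=\alpha\,\theta^\pm(\bar w)+\varrho\,\theta^\pm(\bar y). \tag{23}
$$

The Jacobian of the pair $(w_*,\bar y)$ is $\alpha\bar J$.

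**Lemma 1.** *If $r_1$ is large enough, then $\alpha>0$ for $r_1\le r<r_*$, and $\alpha<0$ for $r_*<r<\infty$.*

*Proof.* The solutions $w_*$ and $\bar w$ are independent, so $\varrho$ never vanishes and is positive. It suffices to show that $\partial_vJ<0$ at every zero of $\alpha$.

Choose $v$ so that $(\theta^+_v,\theta^-_v)=(1,p)$ along the curve. At a given zero, scale $w_*$ by a positive constant so that $\theta^\pm_u=\theta^\pm_v$. Equations (17) then give $\partial_u=\partial_v+(c_1-c_2)W$, where

$$
\theta^\pm(W)=0,\qquad\nabla\psi_-(W)=1,\qquad\nabla\psi_+(W)=-p .
$$

Let $X^\pm=\nabla_v\theta^\pm_u$, which equals $\nabla_u\theta^\pm_v$ by Eq. (9). Then

$$
\partial_vJ=2p\,\omega(\partial_v)-\partial_vp+X^--pX^+ .
$$

To find $X^\pm$, evaluate $\nabla\Psi_\pm=\nabla b_\pm\wedge\theta^\pm\mp\psi_\pm d\omega$ on $(\partial_u,\partial_v)$ and use Eqs. (17). With $e=c_1-c_2$, this gives

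$$
\begin{aligned}
X^-+p\,\partial_v\ln e+p\,W(c_1)&=\nabla_Wb_+-\psi_+\,d\omega(W,\partial_v),\\
-X^+-\partial_v\ln e+W(c_2)&=p\,\nabla_Wb_-+\psi_-\,d\omega(W,\partial_v).
\end{aligned}
$$

Add $p$ times the second equation to the first, and use $c_1+c_2=4/a-4$:

$$
X^--pX^+=\nabla_Wb_++\frac{4p}a\,W(\ln a)+p^2\nabla_Wb_--(\psi_+-p\psi_-)\,d\omega(W,\partial_v). \tag{24}
$$

We now expand in $x$. By Eqs. (9) and (10), $W(r)=W(\psi)=0$ and $\nabla r_\pm(W)=-\sigma\nabla\psi_\pm(W)/(2\mu)$. Since $\sigma=1+r_+r_-$ and $\mu=r+\frac12(r_+\psi_-+r_-\psi_+)$, it follows that

$$
W(\ln\sigma)=-\frac x2+O(x^2),\qquad W(\ln\mu)=\frac x2+O(x^2),\qquad W(\ln a)=-2x+O(x^2).
$$

On the background,

$$
b_\pm=\frac{D^2x}{3M}[1+O(x)],\qquad \frac{4p}{a}=b_++O(x^3),
$$

where the second relation follows from $c_1p=\Psi_+(\partial_v)$.

The first two terms of Eq. (24) are therefore $\frac12xb_+$ and $-2xb_+$, up to $O(x^3)$. The third is $O(x^{13})$. The last is $O(x^5)$ by Eq. (13), because $S_\pm=O(1)$ and $\nabla r_\pm=O(x^2)$ on both $W$ and $\partial_v$.

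Finally, $2p\,\omega(\partial_v)-\partial_vp=O(x^8)$. Hence

$$
\partial_vJ\big|_{J=0}=-\frac{D^2}{2Mr^2}\,\big[1+O(1/r)\big]<0 . \qquad∎ \tag{25}
$$

Physically, the dilaton's speed depends on its own gradient through $\beta=\sigma/\mu^2$. On a hairy background, the rear of a packet can therefore catch up with its front.

### B. Nonlinear evolution of a thin packet

Suppose that $\Sigma$ coincides with $t=0$ for $|r-r_0|\le1$, and let $s_0=-u_0$ label the point $r=r_0$. Let $w_*$ be any solution of the transport equation on $u=u_0$ such that, at $r_0$,

$$
\alpha>0,\qquad(\theta^++\theta^-)(w_*)>0 . \tag{26}
$$

Scale it so that $(\theta^++\theta^-)(w_*-\bar y)=0$ there.

Define $\mathcal O_\epsilon$ as the set of initial data for which

$$
|z-\bar z|+|y-\bar y|+\big|w-(1-f)\bar w-f\,w_*(s_0)\big|<\epsilon\quad\text{on }\Sigma \tag{27}
$$

for some continuous $f(s)\in[0,1]$ that attains the value $1$ and is supported in $|s-s_0|<\epsilon$. This set is open. Appendix C shows that it contains the Cauchy data described in the theorem.

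**Lemma 2.** *For small $\epsilon$ and all data in $\mathcal O_\epsilon$, Eq. (19) has a smooth solution on the whole of $\mathcal T$. It satisfies $z=\bar z+O(\epsilon)$, $y=\bar y+O(\epsilon)$ and*

$$
w=[1-f(-u)]\,\bar w+f(-u)\,w_*(v)+O(\epsilon). \tag{28}
$$

*Proof.* A semilinear hyperbolic system with smooth coefficients and data has a unique local smooth solution. This solution continues as long as it stays in a compact subset of the domain of the coefficients [16]. It therefore suffices to prove the estimates.

Let $E(\tau)$ be the supremum of $|z-\bar z|+|y-\bar y|$ over $u+v\le\tau$. Assume that $E$ is below a small fixed constant. Integrating the equation for $w$, which is linear in $w$, gives for $u+v\le\tau$

$$
|w-\bar w|\le C\Big[f(-u)+\epsilon+\int_0^\tau E\Big].
$$

Insert this in the equations for $z$ and $y$, and integrate in $u$. Since $\int f\le2\epsilon$,

$$
E(\tau)\le C\epsilon+C\int_0^\tau E .
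$$

Gronwall's inequality gives $E=O(\epsilon)$, which improves the assumption. The solution thus exists on $\mathcal T$, and Eq. (28) holds outside the band $|u-u_0|\le\epsilon$.

Inside the band, the linear equation for $w$ has coefficients within $O(\epsilon)$ of those of the transport equation on $u=u_0$. Equation (28) follows by superposition. ∎

Statement 1 of the theorem follows. Moreover,

$$
x^2J=\big[1-f(-u)+f(-u)\,\alpha(v)\big]\,\bar x^2\bar J+O(\epsilon). \tag{29}
$$

### C. An outgoing packet: a singularity visible along a light ray

Take any $r_0$ between $r_1+1$ and $r_*$, and take $w_*$ from Lemma 1. Conditions (26) hold because $\alpha,\varrho>0$ at $r_0$.

Let $v_*$ label the point $r=r_*$ on $u=u_0$. Fix $\ell>0$ so small that, for $|v-v_*|\le2\ell$ on that curve, $\theta^+(w_*)>0$ and $|r-r_*|<\kappa/2$. For small $\epsilon$, Eq. (29) shows that:

- $J>0$ outside the band;
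- $J>0$ for $v\le v_*-\ell$;
- $J<0$ at $v=v_*+\ell$ wherever $f=1$.

Consider the vector field

$$
V=\eta^-_u\,\partial_v-\eta^-_v\,\partial_u .
$$

It is smooth on $\mathcal T$, with $\theta^-(V)=0$ and $\theta^+(V)=J$. Where $J>0$, its orbits are outgoing radial null geodesics. Equation (B1) and Lemma 2 give $\eta^-_v>0$ for all $x>0$, so $u$ decreases along them. In other words, light overtakes the packet.

Near $v_*$, the orbits cross the band as graphs over $u$, with slope bounded independently of $\epsilon$. Each therefore changes $v$ by only $O(\epsilon)$. Order them by their value of $v$ at the front edge $u=u_0-\epsilon$.

By the three properties above and compactness, there is a lowest orbit containing a zero of $J$. Below it, $J>0$. Let $q$ be the zero on this orbit with the smallest $u$. Then $|v(q)-v_*|\le2\ell$, so $|r(q)-r_*|<\kappa$.

Between $q$ and the front edge we have $J>0$, and also $\theta^+_u>0$ by Eq. (28). Hence

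$$
\theta^+_v\theta^-_u=J+\theta^+_u\theta^-_v>0 ,
$$

so $v$ increases along the orbit. The past of each of these points consists of the point itself, points below the orbit, and points ahead of the band. This part of the orbit therefore lies in $\mathcal M$.

Ahead of the band, $J>0$ and $\eta^-_u$ has a positive lower bound. The orbit cannot reenter the band, since $u$ decreases. It cannot cross $\Sigma$, where $V(u+v)=-\eta^-(y-w)>0$. It therefore stays in $\mathcal M$ and reaches $v=1$.

An affine parameter is $\int\exp(\int\omega)\,\theta^+$. It is finite at $q$, because $\omega$ and $\theta^+$ are smooth there. Since $\theta^+_u\theta^-_v>0$ at $q$, Eq. (21) gives $\mathcal G\to-\infty$ as the ray is followed back to $q$. This proves statements 2 and 3 for outgoing data.

### D. An ingoing packet: arbitrarily small initial perturbations of the curvature

The outgoing packet has small energy but need not have small curvature. We now send in a weak packet from far away, as in the experiments of Ref. [5].

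The transport equation is regular at $x=0$, and its solutions with $\eta^-(w)=0$ there form a line. By Lemma 1, different values of $r_*$ give nonproportional solutions. After an arbitrarily small change of $r_*$, we may thus assume $\eta^-(w_*)\ne0$ at $x=0$.

The solution $-w_*$ has positive Jacobian for $r>r_*$ and negative Jacobian for $r<r_*$. Consequently $\eta^-(-w_*)>0$ at $x=0$, while $\theta^+(w_*)=O(x^5)$ by Eq. (B1). So $-w_*$ satisfies conditions (26) at every sufficiently large $r_0$.

Reflecting $t\to-t$ turns $-w_*$ into a solution $y_*$ of the transport equation along the ingoing characteristic from $r_0$. The corresponding initial perturbation of the curvature is $O(1/r_0)$ once the packet is thin enough (Appendix C). Fix $r_0$ so large that this is less than $\kappa$.

For $r<r_0-1$, let $\Sigma$ be a spacelike curve that closely follows the ingoing light ray from $(t,r)=(0,r_0-1)$. This curve lies ahead of the packet, in the unperturbed region. The packet lags behind it by an advanced time of order one. Hence $\mathcal T$ contains the packet's path down to a radius smaller than $r_*$.

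Both $\partial_uz=Zw$ and $\partial_vz=Zy$ hold, so Lemma 2 remains valid with $(u,w)$ and $(v,y)$ exchanged. As before, $J$ is positive outside the band and until shortly before $r_*$, and it takes negative values shortly after.

Let $q$ be a zero of $J$ with the smallest $u$. It lies near $r_*$, and the entire region $u<u(q)$, $v<1$ belongs to $\mathcal M$.

At $q$, the vectors $(\theta^\pm_u)$ and $(\theta^\pm_v)$ are parallel. The first has positive components, because $w=\bar w+O(\epsilon)$. The second is nonzero, because $y$ solves a linear equation with nonzero data. Thus $\theta^+_u\theta^-_v\ne0$, and $\mathcal G$ diverges at $q$.

The outgoing characteristics with $u\uparrow u(q)$ pass arbitrarily close to $q$ and reach null infinity. This proves statements 2 and 3 for ingoing data.

### E. Incompleteness of null infinity

In both experiments, no point with $u\ge u(q)$ and $v\ge v(q)$ belongs to a development, however $\Sigma$ is continued inward. An observer at large constant $r$ has $v>v(q)$, and so leaves $\mathcal M$ no later than $u=u(q)$.

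Along this worldline $\theta^+=\theta^-$, so the proper time is $2\int\eta^-$. The form $\eta^-$ is smooth on $\mathcal T$, and the level curves of $x$ converge smoothly to $v=1$. The proper time from $\Sigma$ to the boundary of $\mathcal M$ therefore stays bounded as $r\to\infty$. Future null infinity ends at a finite retarded time, which completes the proof of the theorem. ∎

### F. Horizonless data

The outgoing experiment uses only the static end $r\geq r_1$ of the initial slice. The interior is arbitrary, and the total mass may lie on either side of the minimum BH mass.

**Corollary.** *Naked singularities form stably from smooth, strictly hyperbolic, asymptotically flat spherical data on $\mathbb R^3$ with no trapped spheres and arbitrarily small positive mass.*

*Proof.* Take time-symmetric data that are flat near the center. Set $dQ/dr=\mathcal F+\zeta j(r)$, where $j\ge0$ is a nonzero smooth bump and $\zeta$ is small. Determine $\psi$ and $m$ from Eqs. (9) and (12).

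These equations are regular at $m=0$ and at $x=0$. They give $r^2Q=\zeta\int_0^r r^2j\,dr+O(\zeta^2)$ and

$$
M=\frac14\int kr^2Q^2\,dr+O(\zeta^3)>0 .
$$

The data thus have a static hairy end, with $M=O(\zeta^2)$, small $\sigma$, and $P$ close to $h$ everywhere. Add an outgoing packet in that end and apply the theorem. ∎

## VI. Concluding discussion

Reference [5] defines a violation of weak cosmic censorship as naked-singularity formation from typical regular data. We have shown that this occurs for open sets of data in spherically symmetric EdGB gravity, and that null infinity is then incomplete. It requires neither Hawking radiation, nor a phantom field, nor a mass near the critical one.

The analysis also separates two ways in which the theory breaks down. Hyperbolicity is lost when the first-order scalar $\Delta$ changes sign, while the curvature blows up when $J$ vanishes. The scheme (19) passes regularly through the second event. It cannot pass through the first, which is the one met in Ref. [5]. The end state of slow evaporation through the minimum mass therefore remains open.

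The scope of the result is limited in four further ways.

- Openness and hyperbolicity refer to spherical symmetry, as in Refs. [5,7–10]. We do not claim that nonspherical perturbations remain well posed near the singularity.
- The solutions leave the weakly coupled regime of Ref. [20] before becoming singular. The theorem concerns the exact theory (1), not an ultraviolet completion.
- Inside the ingoing packet, the outgoing characteristic becomes superluminal, and near $q$ it is past directed with respect to the metric. This is why visibility is stated there in terms of characteristics. In the outgoing experiment, both characteristics are future directed and timelike throughout the past of $q$.
- The state stays bounded at the singularity, so a continuation as a weak solution may exist. We have not studied this possibility.

## Appendix A: Compatibility of the equations

We show that, on the plane spanned by any pair $(w,y)$, the rules (9), (11) and (12) imply $d^2z=0$ and Eq. (13). By continuity we may assume $x>0$ and $J\ne0$.

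On that plane, write $\nabla\psi_a=\psi_{ab}\theta^b$ and $\nabla r_a=H_{ab}\theta^b$. By Eq. (18), $\psi_{ab}$ is symmetric and satisfies Eq. (7). By Eq. (10), $H$ is symmetric and satisfies Eq. (3). Therefore

$$
d^2\psi=\nabla\psi_a\wedge\theta^a=0,\qquad d^2r=\nabla r_a\wedge\theta^a=0 .
$$

Since $d^2A=d^2B=0$ by definition, only $d^2N$ remains.

Let $K_0$ be the value of $K$ prescribed by Eq. (4). Then Eq. (7) is Eq. (5) with $K=K_0$. Let a tilde denote the cofactor, $\tilde H=(\operatorname{tr}H)h-H$. We have

$$
\begin{gathered}
\nabla\sigma=-2H\nabla r,\qquad\nabla\mu=S\nabla r-H\nabla\psi,\qquad \operatorname{div}T=\Box\psi\,\nabla\psi,\\
\tilde HS+\tilde SH=\langle S,H\rangle h,\qquad \tilde HH=(\det H)h,\qquad\tilde T=-T .
\end{gathered}
$$

It follows that

$$
\begin{aligned}
&2\tilde H\nabla\mu-\tilde S\nabla\sigma-\operatorname{div}(kr^2T)\\
&\quad=\big(2\langle S,H\rangle+krY\big)\nabla r-\big[2\det H+kr^2\Box\psi+2kr\nabla r\cdot\nabla\psi+\tfrac12k'r^2Y\big]\nabla\psi\\
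&\quad=K_0\,(2\mu\nabla r+\sigma\nabla\psi).
\end{aligned}\tag{A1}
$$

For any one-form $\xi$ and symmetric tensor $L$,

$$
\xi\wedge L_{\pm b}\theta^b=\mp2(\tilde L\xi)_\pm\,\theta^+\wedge\theta^- .
$$

Take the covariant exterior derivative of Eq. (10), using $\nabla(\nabla r_\pm)=\pm d^2N-N\,d\omega$ and $\nabla S_\pm=\pm\psi_\pm d\omega$. With Eq. (A1), the result is

$$
\pm2\mu\,d^2N=(2\mu N\pm\sigma\psi_\pm)\,(d\omega+2K_0\,\theta^+\wedge\theta^-).
$$

The sum of these two equations is $\nu\,(d\omega+2K_0\theta^+\wedge\theta^-)=0$. This gives Eq. (13), and then $d^2N=0$.

## Appendix B: Regularity at null infinity

Consider states with $m>0$ and small $x$. Let $O_j$ denote $x^j$ times a smooth function of $z$, or $x^j$ times a combination of $\eta^\pm,dA,dB$ with smooth coefficients. The definitions give

$$
\begin{gathered}
N=1+O_1,\quad x\mu=1+O_2,\quad x\nu=4+O_1,\quad Y=O_3,\quad a=O_6,\quad 1/c_1=O_6,\\
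b_+=O_1,\qquad b_-=O_{-1},\qquad c_2=\frac{2(a+n)}{1-a+\delta}=-x^2A+O_3 .
\end{gathered}
$$

Equations (9), (11) and (12) become

$$
\begin{gathered}
dx=-N(\eta^+-x^2\eta^-),\quad d\psi=B\eta^++xA\eta^-,\quad\omega=m\eta^++O_1,\quad dm=O_0,\\
d\eta^+=(2Nx\,\eta^--\omega)\wedge\eta^+,\qquad d\eta^-=\omega\wedge\eta^- .
\end{gathered}
$$

All of these are smooth at $x=0$. Choose

$$
\begin{aligned}
\pi^1&=x^2(\theta^+-\Psi_-/c_1)&&=\eta^++O_7,\\
\pi^2&=x^{-2}(\Psi_+-c_2\theta^-)+(2NB/x-b_+/x^4)\,\pi^1&&=dB-mB\eta^++A\eta^-+O_1,\\
\pi^3&=\theta^--\Psi_+/c_1&&=\eta^--\tfrac12mB^2x^5\eta^++O_6,\\
\pi^4&=x^{-1}(\Psi_--c_2\theta^+-b_-\pi^3)&&=dA+O_0\,\eta^++O_1 .
\end{aligned}\tag{B1}
$$

In $\pi^2$, the added multiple of $\pi^1$ removes the singular terms proportional to $\eta^+$. In $\pi^4$, the term $-NA\eta^+/x$ from $d\psi_-/x$ cancels the pole of $-c_2\theta^+/x$.

These forms are smooth and independent at $x=0$. For $x>0$, the conditions $\pi^{1,2}(\partial_u)=\pi^{3,4}(\partial_v)=0$ are equivalent to Eqs. (17). Hence $Z$, $\Gamma$ and $\tilde\Gamma$ are smooth at $x=0$. Also $\eta^+_u=O(x^7)$, so $\partial_ux=O(x^2)$.

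## Appendix C: Construction of the initial data

The constraints leave $\Pi(r)$, $Q(r)$ and the slope $\theta^-/\theta^+$ of $\Sigma$ free. They determine $\psi$ and $m$ through Eqs. (9), (11) and (12). The pair $(w,y)$ is then found by decomposing the tangent $d/ds$ as $y-w$. We keep the background slope as a function of $r$.

Let $\rho=ds/dr$ on the background. At $r_0$, the normalization of $w_*$ gives $\alpha+\varrho=1$ in Eq. (23). The vectors

$$
\mathbf t=\rho\,(\bar y-\bar w),\qquad\mathbf t_*=\frac\rho\alpha\,(\bar y-w_*)
$$

therefore have the same components $\theta^\pm$. Let $j_1$ and $j_2$ be the values of $d\Pi$ and $dQ$ on $\mathbf t_*-\mathbf t$.

Take a smooth bump $\chi(r)\in[0,1]$ of width $\epsilon'$, with $\chi(r_0)=1$. Take also a fixed cutoff $\chi_0$ that equals one near $r_0$ and vanishes for $r\ge r_0+1$. Starting from the static data, integrate outward with

$$
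\Pi=j_1\,\chi_0(r)\int_0^r\chi\,dr,\qquad\frac{dQ}{dr}=\mathcal F(r,\psi,m,Q)+j_2\,\chi .
$$

This changes the static equations by terms that are bounded and are $O(\epsilon')$ in $L^1$. Gronwall's inequality in the variable $x$ gives $z=\bar z+O(\epsilon')$ up to $x=0$.

On the support of $\chi$, the tangent $d/dr$ is $(1-\chi)\mathbf t+\chi\mathbf t_*+O(\epsilon')$. Choose the parameter by

$$
ds/dr=\rho\,(1-\chi+\chi/\alpha),
$$

with $\alpha$ evaluated at $r_0$. Rescale it by a factor $1+O(\epsilon')$ so that $s\in[0,1]$. For small $\epsilon'$, Eq. (27) then holds with

$$
f=\frac{\chi/\alpha}{1-\chi+\chi/\alpha}.
$$

These data are unperturbed on the inner side of the packet and exactly static for $r\ge r_0+1$. The slice can be deformed within both static regions, so they are induced by asymptotically flat data on $t=0$.

The parameters $(\phi_\infty,M,D)$ change by $O(\epsilon')$. For the exponential coupling, $\phi_\infty$ can be reset by the symmetry $\phi\to\phi+C$, $g\to e^{-\gamma C}g$.

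It remains to bound the curvature of the ingoing data, which are the time reflection of those built from $-w_*$. Normalize $\bar y$, $\bar w$ and $-w_*$ by $\theta^++\theta^-=1$ at $r_0$, and let $r_0\to\infty$. The last two vectors stay bounded in the basis (B1), because their components $\eta^-$ do not vanish at $x=0$.

Equation (14) then gives $d\psi_\pm=O(1/r_0)$ on these two vectors, while $d\psi_\pm(\bar y)=O(1/r_0^3)$. Also $dr\to1$ on $\bar y$, and $dr\to-1$ on the other two. Hence $j_1,j_2=O(1/r_0)$.

The spatial derivatives of $\Pi$ and $Q$ thus differ from their static values by $O(1/r_0)$, plus an error that vanishes with $\epsilon'$. Equation (7) is linear in the remaining second derivative of $\psi$, with a coefficient of modulus close to one. Equations (3) and (4) then give the Riemann tensor algebraically. All these quantities, compared at equal $r$ in the frame $\theta^\pm$, obey the same bound.
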